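\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,latexsym,fullpage,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\small
\title{\bf A log-Brunn-Minkowski inequality\\ for concentration functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize Let $X_1,\dots,X_m$ be independent log-concave random vectors in $\R^n$, with no symmetry assumed. We prove that the largest probability with which $e^{t_1}X_1+\dots+e^{t_m}X_m$ can fall in a set of given volume is a log-concave function of $(t_1,\dots,t_m)$. The log-Brunn-Minkowski inequality, the B-theorem for even log-concave measures, Saroglou's dual log-Brunn-Minkowski inequality and the recent B-theorem for R\'enyi entropies are all limiting cases. The proof rests on a new trace inequality for log-concave measures. For an isotropic convex body $K$ with outer normal $\nu$, it says that $\int_{\partial K}(Sx\cdot\nu)^2/(x\cdot\nu)\leq|K|\tr(S^2)$ for every symmetric matrix $S$. This inequality involves no curvature, implies the log-Brunn-Minkowski inequality by itself, and is an equality for all $S$ exactly when $K$ is a simplex.
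\end{abstract}

\section{Introduction}

For convex bodies $K,L\subseteq\R^n$ with the origin in their interiors and for $\lambda\in(0,1)$, B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ} introduced the logarithmic combination
$$\lambda\cdot K+_0(1-\lambda)\cdot L=\big\{x\in\R^n\ \big|\ x\cdot u\leq h_K^{\lambda}(u)h_L^{1-\lambda}(u),\ \forall u\in S^{n-1}\big\}\ ,$$
where $h_K$ is the support function of $K$. Their conjecture on its volume $|\cdot|$ was settled this year.

\begin{oldtheorem}\label{A}(The log-Brunn-Minkowski inequality \cite{OAI}) If $K$ and $L$ are symmetric, then
$$|\lambda\cdot K+_0(1-\lambda)\cdot L|\geq|K|^{\lambda}|L|^{1-\lambda}\ .$$
\end{oldtheorem}

Liu, Sun and Xiong \cite{LSX} extended this to bodies with centroid at the origin. By a theorem of Saroglou \cite{Sa2}, Theorem \ref{A} yields the B-theorem: $t\mapsto\mu(e^tK)$ is log-concave whenever $\mu$ is an even log-concave measure and $K$ is symmetric. The Gaussian case had been proved in \cite{CFM}. Saroglou also showed that the inequality is reversed for polar bodies, and gave this the following form.

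\begin{oldtheorem}\label{B}(The dual log-Brunn-Minkowski inequality \cite{Sa2}) If the convex hull of $x_1,\dots,x_m\in\R^n$ has the origin in its interior, then $t\mapsto|\textnormal{conv}\{e^{t_1}x_1,\dots,e^{t_m}x_m\}|$ is log-convex on $\R^m$.
\end{oldtheorem}

Both theorems can be read as statements about sums
$$Z_t=e^{t_1}X_1+\dots+e^{t_m}X_m\ ,\qquad t\in\R^m\ ,$$
of independent log-concave random vectors. The first concerns the height of the density of $Z_t$, through the formulation in terms of sections of boxes \cite{Sa1}. The second concerns its tails. For a vector $Z$ with density $p$, write $h_\alpha(Z)=\frac1{1-\alpha}\log\int p^\alpha$ for the R\'enyi entropy, defined by continuity at $\alpha=1,\infty$. The strongest result of this kind that we know of is very recent.

\begin{oldtheorem}\label{C}(The entropic B-theorem \cite[Theorem 6.1]{Dar}) If the $X_i$ are independent and have log-concave densities, then $t\mapsto h_\alpha(Z_t)$ is convex, for every order $\alpha>0$.
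\end{oldtheorem}

The main purpose of this paper is to show that these results come from one property of the whole distribution of $Z_t$. For $v>0$ and $\theta\in(0,1)$, set
$$Q_v(Z)=\sup\big\{\PP(Z\in\Omega)\ \big|\ |\Omega|\leq v\big\}\ ,\qquad \mathcal{V}_\theta(Z)=\inf\big\{|\Omega|\ \big|\ \PP(Z\in\Omega)\geq\theta\big\}\ ,$$
where $\Omega$ runs over all Borel sets. The concentration function $v\mapsto Q_v(Z)$ determines the density of $Z$ up to rearrangement. In Section 4 we prove (see Theorem \ref{main} and Corollary \ref{quantile}) that, for all $v$ and $\theta$,
\begin{equation}
t\mapsto Q_v(Z_t)\ \textnormal{ is log-concave}\qquad\textnormal{and}\qquad t\mapsto\mathcal{V}_\theta(Z_t)\ \textnormal{ is log-convex}\ .
\label{intro-main}
\end{equation}
If $\Omega$ ranged only over the translates of one convex body, the first assertion would be the case $\alpha=\infty$ of Theorem \ref{C}. The difficulty, for $n\geq2$, is that the shape of the best set changes with $t$, and a supremum of log-concave functions need not be log-concave. In Section 6 we recover Theorems \ref{A}, \ref{B} and \ref{C} from (\ref{intro-main}). We also obtain that, for $\alpha<1$, the entropy is jointly convex in $t$ and in $\alpha/(1-\alpha)$.

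The proof needs a new inequality for log-concave measures, Theorem \ref{trace}. Section 5 is devoted to its geometric form (see Theorem \ref{bodies}): if $K$ has its centroid at the origin, then
$$\tr\bigg(\Big(\int_{\partial K}a\ x\otimes\nu\Big)^2\bigg)\leq|K|\int_{\partial K}a^2\ x\cdot\nu$$
for every square integrable function $a$ on $\partial K$. Neither the curvature of $K$ nor derivatives of $a$ appear here. Nevertheless, Theorem \ref{A} follows from Theorem \ref{bodies} in a few lines (Remark \ref{remark-lbm}).

The framework of Section 3 is taken from \cite{OAI}. It consists of the moment map \cite{BB} \cite{CK} \cite{Kl}, Fathi's Stein kernel $\tau$ \cite{Fa}, and the divergences of the matrix fields $\tau(D^2f)\tau$. The new step is to replace the Hessian $D^2f$ by the symmetrized derivative of an arbitrary vector field. This leaves enough freedom to make the divergence a prescribed linear map, and there is still an identity whose remainder is a square (Lemma \ref{identity}). None of Theorems \ref{A}, \ref{B}, \ref{C} is used in our proofs.

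\section{Preliminaries}

Our reference for convex bodies is \cite{Sch}. Boundary integrals are taken with respect to the $(n-1)$-dimensional Hausdorff measure, and $\nu$ is the outer unit normal. A convex body is isotropic if its centroid is at the origin and its covariance matrix is a multiple of the identity. We write $(x\otimes y)z=(y\cdot z)x$ and $M:N=\tr(M^TN)$. Inequalities between symmetric matrices refer to the positive semidefinite order. The coordinate indices $a,b,c,e$ are summed when repeated.

A random vector is log-concave if it has a log-concave density on some affine subspace. By Pr\'ekopa's theorem, sums of independent log-concave vectors are log-concave. Three known results will be needed.

\begin{oldtheorem}\label{Caff}(Caffarelli \cite{Ca2}; see also \cite{Ko}) Let $e^{-U}$, $e^{-V}$ be probability densities on $\R^d$, with $D^2U\leq\Lambda I$ and $D^2V\geq\lambda I$ in the sense of distributions, $\lambda,\Lambda>0$. Then the Brenier map from $e^{-U}$ to $e^{-V}$ is $\sqrt{\Lambda/\lambda}$-Lipschitz.
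\end{oldtheorem}

\begin{oldtheorem}\label{CuSa}\cite[Proposition 2]{CS} If log-concave probability densities converge weakly to a probability density, then they converge to it in $L^1$.
\end{oldtheorem}

\begin{oldtheorem}\label{Ber}(Berwald \cite{Be}) Let $X$ be uniform on a convex body $K\subseteq\R^n$ and let $f\geq0$ be concave on $K$. Then $\E f(X)^2\leq\frac{2(n+1)}{n+2}(\E f(X))^2$. Equality holds if and only if the region under the graph of $f$ is a cone with base $K$.
\end{oldtheorem}

Call a smooth function on $\R^d$ \emph{tame} if it and each of its derivatives grow at most polynomially. Call a smooth function $V$ \emph{regular} if $D^2V\geq\lambda I$ for some $\lambda>0$ and each derivative of $V$ of order at least two is bounded. A probability measure has potential $V$ if its density is proportional to $e^{-V}$.

Every log-concave vector is a weak limit of vectors with regular potentials. Indeed, condition it to a large ball, add a small independent Gaussian vector, and multiply the density by $e^{-\varepsilon|x|^2}$. The resulting potential is uniformly convex. It is a quadratic function minus the logarithmic Laplace transform of a compactly supported measure, so it is regular.

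Let $\mu$ have regular potential $V$ and let $\E$ denote integration with respect to $\mu$. Let $\cS$ be the space of smooth functions $f$ with $(1+|x|)^k\partial^\beta f\in L^2(\mu)$ for all $k$ and $\beta$. It contains the tame functions and is stable under differentiation and under multiplication by tame functions. Vector and matrix fields belong to $\cS$ if their entries do. For a vector field $Y$, put
$$\delta Y=\nabla V\cdot Y-\dv Y\ ,$$
and let $\delta$ act on matrix fields row by row. For $f,Y\in\cS$ we have $\E[f\,\delta Y]=\E[\nabla f\cdot Y]$. Moreover,
\begin{equation}
\partial_a(\delta Y)=\delta(\partial_aY)+(\partial_a\partial_bV)Y^b\ ,
\label{commute}
\end{equation}
which gives Bochner's formula
\begin{equation}
\E(\delta Y)^2=\E\big[D^2V(Y,Y)+\tr\big((DY)^2\big)\big]\ .
\label{bochner}
\end{equation}

\section{A trace inequality for log-concave measures}

Throughout this section, $\mu$ is a probability measure on $\R^d$ with regular potential $V$, barycenter $0$ and covariance matrix $\Sigma$. We will prove the following.

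\begin{theorem}\label{trace}
Suppose that $V=V_1+\dots+V_m$, where the $V_i$ are convex and tame. Let $a_1,\dots,a_m\in\R$ and set $B_i=\E[x\otimes\nabla V_i]$, $B=\sum a_iB_i$. If $S$ is a matrix such that $S\Sigma$ is symmetric, then
\begin{equation}
2\tr(SB)-\tr(S^2)\leq\sum_{i=1}^ma_i^2\tr B_i\ .
\label{trace-S}
\end{equation}
In particular,
\begin{equation}
\tr(B^2)\leq\sum_{i=1}^ma_i^2\tr B_i\ .
\label{trace-B}
\end{equation}
\end{theorem}

Since $\sum B_i=I$, inequality (\ref{trace-B}) would be elementary if the $B_i$ were positive semidefinite for some scalar product. This is so for quadratic $V_i$, but not in general.

We start with two technical lemmas. The first is Fathi's construction \cite{Fa}, supplied with the bounds that we need.

\begin{lemma}\label{kernel}
There is a tame convex function $\psi$ such that $\tau=(D^2\psi)^{-1}$ has these properties:
\begin{enumerate}[i)]
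\item $C^{-1}I\leq\tau\leq CI$ and $|D^k\tau(x)|\leq C_k(1+|x|)^k$ for all $k$.
\item $\delta\tau=x$.
\item The tensor $T^{abc}=\tau^{ce}\partial_e\tau^{ab}$ is symmetric in its three indices.
\end{enumerate}
\end{lemma}
Proof. Let $\lambda I\leq D^2V\leq\Lambda I$. Consider the set $\mathcal C$ of $C^{1,1}$ functions $\varphi$ with $\varphi(0)=0$, $\nabla\varphi(0)=0$ and $\Lambda^{-1}I\leq D^2\varphi\leq\lambda^{-1}I$. It is convex and compact in $C^1_{loc}$. Given $\varphi\in\mathcal C$, take the Brenier potential from the measure with potential $\varphi$ to $\mu$, and subtract its tangent affine function at $0$. By Theorem \ref{Caff}, applied to the Brenier map and to its inverse, the result lies in $\mathcal C$. It depends continuously on $\varphi$, by the stability of optimal maps. The Schauder-Tychonoff theorem gives $\varphi\in\mathcal C$ and $x_0\in\R^d$ such that $\nabla\varphi+x_0$ pushes the measure with potential $\varphi$ to $\mu$. As $\int\nabla\varphi\,e^{-\varphi}=0$ and $\mu$ is centered, $x_0=0$. Hence
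$$\log\det D^2\varphi=V(\nabla\varphi)-\varphi+\textnormal{const}\ .$$

Fix $y$, put $r=(1+|y|)^{-1}$ and $\varphi_r(z)=r^{-2}\big(\varphi(y+rz)-\varphi(y)-r\nabla\varphi(y)\cdot z\big)$. Then $\varphi_r\in\mathcal C$ and
$$\log\det D^2\varphi_r=V\big(\nabla\varphi(y)+r\nabla\varphi_r\big)-r\nabla\varphi(y)\cdot z-r^2\varphi_r+\textnormal{const}(y)\ .$$
The left side is bounded. The right side is a smooth function of $(z,\varphi_r,\nabla\varphi_r)$, whose derivatives of positive order are bounded on bounded sets, uniformly in $y$. Caffarelli's interior $C^{2,\alpha}$ estimate \cite{Ca1} and the Schauder estimates now bound every derivative of $\varphi_r$ at $0$, uniformly in $y$. Thus $\varphi$ is smooth and $|D^{k+2}\varphi(y)|\leq C_k(1+|y|)^k$.

Let $\psi$ be the Legendre transform of $\varphi$, so that $\tau(\nabla\varphi)=D^2\varphi$. Since $\nabla\varphi$ is bi-Lipschitz, (i) follows and $\psi$ is tame. Also $T(\nabla\varphi)=D^3\varphi$, which is (iii). Finally, for compactly supported $f$, integration by parts gives $\int f(\nabla\varphi)\nabla\varphi\,e^{-\varphi}=\int D^2\varphi\,\nabla f(\nabla\varphi)\,e^{-\varphi}$. This says that $\E[fx]=\E[\tau\nabla f]$, which is (ii). $\Box$
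\\
\\
Define the symmetric operator
$$Af=\delta(\tau\nabla f)=x\cdot\nabla f-\tau:D^2f\ .$$
It fixes the linear functions. As observed in \cite{OAI},
\begin{equation}
\delta\big(\tau(D^2f)\tau\big)=\tau\nabla(A-1)f\ .
\label{gradient}
\end{equation}
Indeed, by (ii) and (iii), the $a$-th component of either side is $\tau^{ae}f_{eb}x^b-T^{abc}f_{bc}-\tau^{ae}\tau^{bc}f_{ebc}$, where subscripts denote derivatives. For a vector field $\eta$, let $\epsilon(\eta)$ be the symmetric part of $D\eta$.

\begin{lemma}\label{solve}
Let $\mathcal L$ be either the operator $A$ on functions, or the operator $\eta\mapsto\delta(\tau\epsilon(\eta)\tau)$ on vector fields. Let $\kappa\in\R$ and let $F\in\cS$ be orthogonal in $L^2(\mu)$ to the kernel of $\mathcal L-\kappa$ in $\cS$. Then $\mathcal L\eta-\kappa\eta=F$ for some $\eta\in\cS$.
\end{lemma}
Proof. Write $\cD=\nabla$ in the first case and $\cD=\epsilon$ in the second. The bilinear form of $\mathcal L$ is $\E\la\cD\eta,\cD\zeta\ra$, where the scalar product $\la\cdot,\cdot\ra$, built from $\tau$, is uniformly equivalent to the Euclidean one. Let $H^1$ be the closure of $C_c^\infty$ in the first Sobolev norm of $\mu$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. We claim that
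\begin{equation}
\big\|(1+|x|)\eta\big\|^2\leq C\|\eta\|_{H^1}^2\leq C'\big(\|\cD\eta\|^2+\|\eta\|^2\big)\ .
\label{garding}
\end{equation}
The first inequality follows from $\E[f^2\,\delta x]=2\E[f\,x\cdot\nabla f]$, because $\delta x\geq c|x|^2-C$. The second is trivial for $\cD=\nabla$. For $\cD=\epsilon$, use $|D\eta|^2=2|\epsilon(\eta)|^2-\tr((D\eta)^2)$ and (\ref{bochner}).

By (\ref{garding}) and Rellich's theorem, $H^1$ embeds compactly in $L^2(\mu)$, and the Fredholm alternative applies to $\mathcal L-\kappa$. It therefore suffices to show that, for any $F\in\cS$, every weak solution $\eta\in H^1$ lies in $\cS$.

Suppose that $(1+|x|)^k\eta\in L^2(\mu)$, and let $\rho=\min(1+|x|,R)^k$, so that $|\nabla\rho|\leq k\rho$. Pointwise,
$$\la\cD(\rho\eta),\cD(\rho\eta)\ra\leq\la\cD\eta,\cD(\rho^2\eta)\ra+C|\nabla\rho|^2|\eta|^2\ .$$
Testing the equation with $\rho^2\eta$, we get $\|\cD(\rho\eta)\|^2\leq C_k(\|\rho\eta\|^2+\|\rho F\|^2)$. Letting $R\to\infty$ in (\ref{garding}) gives $(1+|x|)^{k+1}\eta\in L^2(\mu)$. By induction, this holds for all $k$.

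Now let $U$ be the ball with center $x_0$ and radius $r=(1+|x_0|)^{-1}$, and let $U'$ be the concentric ball of half the radius. The oscillation of $V$ on $U$ is bounded uniformly in $x_0$. When $U$ is rescaled to the unit ball, the equation becomes a strongly elliptic system. By Lemma \ref{kernel} (i), its ellipticity constant and the $C^j$ norms of its coefficients are controlled uniformly in $x_0$. Interior regularity shows that $\eta$ is smooth and
$$\|D^j\eta\|_{L^2(U')}\leq C_jr^{-j}\big(\|\eta\|_{L^2(U)}+\|F\|_{H^j(U)}\big)\ .$$
Square this, multiply by $r^{-2k}e^{-V(x_0)}$, and sum over a family of balls $U$ with bounded overlap for which the $U'$ cover $\R^d$. We conclude that $\eta\in\cS$. $\Box$
\\
\\
The next identity is the key point of the paper.

\begin{lemma}\label{identity}
Let $\eta\in\cS$ be a vector field. Set $N=\tau\epsilon(\eta)$, $M=N\tau$ and $Y=\delta M$. Define symmetric matrices $J^a$ by $2J^a_{bc}=\partial_bN^a_c+\partial_cN^a_b$, where $N^a_b$ is the entry of $N$ in row $a$ and column $b$. Put $|J|^2=(\tau^{-1})_{ae}\tr(J^a\tau J^e\tau)\geq0$. Then
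\begin{equation}
\E\big[D^2V:M\tau^{-1}M\big]+2\,\E|J|^2=\E\tr(N\,DY)+\E\big[Y\cdot(A-1)\eta\big]\ ,
\label{key}
\end{equation}
where $A$ acts on each component of $\eta$.
\end{lemma}
Proof. We first show that, for each $a$,
\begin{equation}
2(\tau^{-1})_{ae}\,\tau J^e\tau=\partial_aM+\tau(D^2\eta_a)\tau\ .
\label{pointwise}
\end{equation}
With $\eta$ regarded as a 1-form, this relation is covariant under linear changes of coordinates. So we may assume that $\tau=I$ at the point in question. Write $\epsilon=\epsilon(\eta)$. By the symmetry of $T$,
\begin{eqnarray*}
2J^a_{bc}&=&\partial_b\epsilon_{ac}+\partial_c\epsilon_{ab}+T^{abe}\epsilon_{ec}+T^{ace}\epsilon_{eb}\ ,\\
\partial_aM^{bc}&=&\partial_a\epsilon_{bc}+T^{abe}\epsilon_{ec}+T^{ace}\epsilon_{eb}\ ,\\
\partial_b\partial_c\eta_a&=&\partial_b\epsilon_{ac}+\partial_c\epsilon_{ab}-\partial_a\epsilon_{bc}\ .
\end{eqnarray*}
The first line is the sum of the other two, which proves (\ref{pointwise}). Both matrices on the right side of (\ref{pointwise}) are symmetric, so pairing with $J^a$ gives
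$$2|J|^2=\partial_bN^a_c\ \partial_aM^{cb}+\partial_bN^a_c\ \big(\tau(D^2\eta_a)\tau\big)^{cb}\ .$$
We integrate each term by parts. By (\ref{commute}), $\delta(\partial_aM)^c=\partial_aY^c-M^{cb}\partial_a\partial_bV$. Since $NM=M\tau^{-1}M$,
$$\E\big[\partial_bN^a_c\ \partial_aM^{cb}\big]=\E\tr(N\,DY)-\E\big[D^2V:M\tau^{-1}M\big]\ .$$
By (\ref{gradient}), applied to $f=\eta_a$,
$$\E\big[\partial_bN^a_c\,\big(\tau(D^2\eta_a)\tau\big)^{cb}\big]=\E\big[N^a_c\tau^{cb}\,\partial_b(A-1)\eta_a\big]=\E\big[M^{ab}\,\partial_b(A-1)\eta_a\big]=\E\big[Y\cdot(A-1)\eta\big]\ .$$
Adding the two equalities gives (\ref{key}). $\Box$

\begin{lemma}\label{linear}
If $S\Sigma$ is symmetric, there is a symmetric matrix field $M\in\cS$ with
$$\delta M=Sx\qquad\textnormal{and}\qquad\E\big[D^2V:M\tau^{-1}M\big]\leq\tr(S^2)\ .$$
\end{lemma}
Proof. The kernel of $\eta\mapsto\delta(\tau\epsilon(\eta)\tau)$ consists of the fields with $\epsilon(\eta)=0$. These are the fields $x_0+Ox$, with $O$ skew-symmetric. We have $\E[Sx\cdot(x_0+Ox)]=O:S\Sigma=0$. By Lemma \ref{solve}, there is $\eta\in\cS$ for which $Y=Sx$, in the notation of Lemma \ref{identity}.

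The last term of (\ref{key}) vanishes, because $A$ is symmetric and $AY=Y$. Next, $N=M\,D^2\psi$, so
$$\E N=\E[Y\otimes\nabla\psi]=S\,\E[x\otimes\nabla\psi]=S\,\E[\tau D^2\psi]=S\ .$$
Since $DY=S$, the right side of (\ref{key}) equals $\tr(S^2)$. $\Box$
\\
\\
Proof of Theorem \ref{trace}:\\
For a symmetric matrix $M$ and $s\in\R$, expanding $(M-s\tau)\tau^{-1}(M-s\tau)\geq0$ gives
\begin{equation}
2sM\leq s^2\tau+M\tau^{-1}M\ .
\label{amgm}
\end{equation}
Take $M$ from Lemma \ref{linear}. Then $\tr(SB_i)=\E[Sx\cdot\nabla V_i]=\E[M:D^2V_i]$, and similarly $\tr B_i=\E[\tau:D^2V_i]$. Pair (\ref{amgm}), for $s=a_i$, with $D^2V_i\geq0$ and sum over $i$. We get
$$2\tr(SB)\leq\sum a_i^2\tr B_i+\E\big[D^2V:M\tau^{-1}M\big]\leq\sum a_i^2\tr B_i+\tr(S^2)\ ,$$
which is (\ref{trace-S}). A linear change of variables conjugates the $B_i$, so in proving (\ref{trace-B}) we may assume that $\Sigma=I$. For $S=(B+B^T)/2$, we have $2\tr(SB)-\tr(S^2)=\tr(S^2)\geq\tr(B^2)$. $\Box$
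\\
\\
When $\eta$ is a gradient, Lemma \ref{identity} gives back the tensor estimate of \cite{OAI}, whose form without symmetry is in \cite{LSX}. We will use this estimate too, so we derive it.

\begin{lemma}\label{tensor}\textnormal{\cite{OAI} \cite{LSX}}
Let $g\in\cS$ be orthogonal to the affine functions. There is a symmetric matrix field $M\in\cS$ such that $Y=\delta M$ satisfies $\delta Y=g$ and
$$\E\big[D^2V(Y,Y)+D^2V:M\tau^{-1}M\big]\leq\E g^2\ .$$
\end{lemma}
Proof. The kernel of $A$ consists of the constants. If $f\in\cS$ and $Af=f$, then (\ref{gradient}) gives $\E[\tau(D^2f)\tau:D^2f]=0$, so $f$ is linear. By Lemma \ref{solve}, $g=Af_1$ for some $f_1\in\cS$. As $\E[xf_1]=\E[xAf_1]=0$, the same lemma gives $f\in\cS$ with $(A-1)f=f_1$.

Use Lemma \ref{identity} with $\eta=\nabla f$. By (\ref{gradient}), $Y=\tau\nabla f_1$, so $\delta Y=g$. Integration by parts gives $\E[Y\cdot A\eta]=\E\tr(N\,DY)$ and $\E[Y\cdot\eta]=\E\tr(N^2)$. The matrices $N\tau$ and $(DY)\tau$ are symmetric, the latter by Lemma \ref{kernel} (iii). Hence $\tr((DY-N)^2)\geq0$, and (\ref{key}) yields
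$$\E\big[D^2V:M\tau^{-1}M\big]\leq\E\big[2\tr(N\,DY)-\tr(N^2)\big]\leq\E\tr\big((DY)^2\big)\ .$$
The lemma follows from (\ref{bochner}). $\Box$

\section{Log-concavity of the concentration function}

We now come to our main result.

\begin{theorem}\label{main}
Let $X_1,\dots,X_m$ be independent log-concave random vectors in $\R^n$ and let $v>0$. Then the function
$$\R^m\ni t\mapsto Q_v(Z_t)=\sup_{|\Omega|\leq v}\PP\big(e^{t_1}X_1+\dots+e^{t_m}X_m\in\Omega\big)$$
is log-concave.
\end{theorem}

\begin{corollary}\label{quantile}
The function $(t,s)\mapsto Q_{e^s}(Z_t)$ is log-concave on $\R^{m+1}$. If $Z_0$ has a density and $\theta\in(0,1)$, then $t\mapsto\mathcal V_\theta(Z_t)$ is log-convex.
\end{corollary}
Proof. The first claim holds because $Q_{e^s}(Z_t)=Q_1(e^{-s/n}Z_t)$. It shows that $\{(t,s)\ |\ Q_{e^s}(Z_t)\geq\theta\}$ is convex, and this set is the epigraph of $t\mapsto\log\mathcal V_\theta(Z_t)$. $\Box$

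\begin{remark}
If the $X_i$ are uniform on convex bodies $K_i$, then $\mathcal V_\theta(Z_t)$ is the least volume of a restricted Minkowski sum of the bodies $e^{t_i}K_i$, in the sense of \cite{SV}, that uses a proportion $\theta$ of their product.

The assumption of log-concavity cannot be dropped. Let $X_1$ be a random sign and let $X_2$ be uniform on $[0,1]$. Then $s\mapsto Q_1(e^sX_1+X_2)$ is non-constant and at least $1/2$ on $\R$, so it is not log-concave.
\end{remark}

Two lemmas are needed for the proof of Theorem \ref{main}. For the first one, suppose that $m\geq2$ and that $X_i$ has regular potential $V_i$. Fix $a_1,\dots,a_m\in\R$. For real $t$, let $p_t$ be the density of $\sum e^{ta_i}X_i$. It is positive and smooth in $(t,z)$. Write $Z=\sum X_i$ and $p=p_0=e^{-W}$. By Pr\'ekopa's theorem, $W$ is uniformly convex. Define the smooth fields
$$u(z)=\E\Big[\sum a_iX_i\ \Big|\ Z=z\Big]\ ,\quad w(z)=\E\Big[\sum a_i^2X_i\ \Big|\ Z=z\Big]\ ,\quad C(z)=\Cov\Big[\sum a_iX_i\ \Big|\ Z=z\Big]\ .$$
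Differentiating $\E f(\sum e^{ta_i}X_i)$ for a test function $f$, we find that, at $t=0$,
\begin{equation}
\dot p=-\dv(pu)\ ,\qquad\ddot p=\dv\dv\big(p\,(u\otimes u+C)\big)-\dv(pw)\ .
\label{evolution}
\end{equation}
Set $|\xi|_W^2=\xi\cdot(D^2W)^{-1}\xi$ and
$$\Theta=\dv w-\tr\big((Du)^2\big)\ .$$

\begin{lemma}\label{conditional}
At every point of $\R^n$,
\begin{enumerate}[i)]
\item $\Theta\geq0$,
\item $\Theta\geq\dv\dv C-C:D^2W+|\nabla\dv u|_W^2$.
\end{enumerate}
\end{lemma}

For $n=1$, part (i) is equivalent to Efron's theorem \cite{Ef} that $\E[X_i\,|\,Z=z]$ is non-decreasing in $z$. Part (ii) is the infinitesimal form of the case $\alpha=\infty$ of Theorem \ref{C}.
\\
\\
Proof. On $(\R^n)^m$, let $\pi(x)=\sum x_i$, $\Delta x=(a_1x_1,\dots,a_mx_m)$ and $V(x)=\sum V_i(x_i)$. Put $E=\ker\pi$ and $\bar x(z)=\E[(X_1,\dots,X_m)\,|\,Z=z]$. Thus $u=\pi\Delta\bar x$ and $w=\pi\Delta^2\bar x$.

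We begin with two normalizations. Translating the $X_i$ shifts the variable $z$ and adds constants to $u$ and $w$. Multiplying all the densities of the $X_i$ by the same function $e^{\xi\cdot x}$ leaves the conditional laws unchanged and adds an affine function to $W$. Neither operation affects the assertion. So it is enough to work at $z=0$, assuming that $\bar x(0)=0$ and $\nabla W(0)=0$. The conditional law at $0$ is then the centered measure $\mu$ on $E$ with regular potential $V|_E$. For the rest of the proof, $\E$ refers to $\mu$, and $V_i$ is regarded as a function on $(\R^n)^m$.

(i) For $y\in(\R^n)^m$, let $Py=\E[(\nabla V\cdot y)\,x]\in E$. The fiber of $\pi$ over $\varepsilon\pi y$ is $E+\varepsilon y$. Differentiating its barycenter at $\varepsilon=0$ gives $D\bar x(0)\,\pi=I-P$. Therefore
$$\Theta=\tr\big(\Delta^2(I-P)\big)-\tr\big((\Delta(I-P))^2\big)=\tr(P\Delta^2)-\tr\big((P\Delta)^2\big)\ .$$
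Apply Theorem \ref{trace} to $V|_E=\sum V_i|_E$. In its notation, $P\Delta|_E=\sum a_iB_i$ and $P\Delta^2|_E=\sum a_i^2B_i$. Since $P$ takes values in $E$, the two traces above can be computed on $E$. Hence $\Theta\geq0$ by (\ref{trace-B}).

(ii) Let $F(t,z)=\log p_t(z)$. As $u$, $w$ and $\nabla W$ vanish at $0$, (\ref{evolution}) gives, at $(0,0)$,
$$\partial_t^2F=\dv\dv C-C:D^2W-\Theta\ ,\qquad\nabla_z\partial_tF=-\nabla\dv u\ ,\qquad D_z^2F=-D^2W\ .$$
By taking a Schur complement, we see that (ii) says that the full Hessian of $F$ at $(0,0)$ is negative semidefinite. It suffices to prove that $\frac{d^2}{dt^2}F(t,t\zeta)\leq0$ at $t=0$, for each $\zeta\in\R^n$.

For any $y$ with $\pi y=\zeta$, we have, up to an affine function of $t$,
$$F(t,t\zeta)=\log\int_E\exp\Big(-V\big(e^{-t\Delta}(x+ty)\big)\Big)dx\ .$$
Put $\gamma=y-\Delta x$ and $g=\nabla V\cdot\gamma$. Each block of $\E\nabla V$ equals $\nabla W(0)=0$, so $\E[\nabla V\cdot\Delta y]=0$. It follows that
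\begin{equation}
\frac{d^2}{dt^2}\Big|_{t=0}F(t,t\zeta)=\Var g-\E\big[D^2V(\gamma,\gamma)+\nabla V\cdot\Delta^2x\big]\ .
\label{second-F}
\end{equation}
Adding a vector of $E$ to $y$ adds the same vector to $\E[gx]$. So we may choose $y$ with $\E[gx]=0$. Let $M$ and $Y$ be the fields on $E$ given by Lemma \ref{tensor} for $g-\E g$. Then
$$\Var g=\E[Y\cdot\nabla g]=\E\big[D^2V(Y,\gamma)\big]-\sum a_i\E[Y\cdot\nabla V_i]=\E\big[D^2V(Y,\gamma)\big]-\sum a_i\E\big[M:D^2V_i\big]\ .$$
Use $2D^2V(Y,\gamma)\leq D^2V(Y,Y)+D^2V(\gamma,\gamma)$, then (\ref{amgm}) with $s=-a_i$, and then Lemma \ref{tensor}. This gives
$$2\Var g\leq\Var g+\E\big[D^2V(\gamma,\gamma)\big]+\sum a_i^2\,\E\big[\tau:D^2V_i\big]\ .$$
The last sum equals $\E[\nabla V\cdot\Delta^2x]$. Thus (\ref{second-F}) is non-positive. $\Box$
\\
\\
The second lemma controls the gain that comes from changing the shape of $\Omega$.

\begin{lemma}\label{levels}
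Let $W$ be a smooth uniformly convex function on $\R^n$, let $R>\min W$ and $\Omega=\{W<R\}$. For every smooth function $f$, there is $\sigma\in\R$ such that, with $\Phi=\int_\Omega f$,
$$\int_{\partial\Omega}\frac{(f+\sigma)^2}{|\nabla W|}-2\sigma\Phi\ \leq\ \int_\Omega f^2+\int_\Omega e^{W-R}|\nabla f|_W^2+\frac{e^{-R}\,\Phi^2}{\int_\Omega e^{-W}}\ .$$
\end{lemma}
Proof. For $r>r_0=\min W$, write
$$\la k\ra_r=\int_{\{W=r\}}\frac{k}{|\nabla W|}\ ,\qquad\omega(r)=|\{W<r\}|\ ,\qquad G(r)=\int_{\{W<r\}}e^{-W}\ .$$
By the coarea formula, $\omega'=\la1\ra_r$ and $G'=e^{-r}\omega'$. For every smooth $k$,
\begin{equation}
\frac{d}{dr}\la k^2\ra_r\leq\big\la|\nabla k|_W^2\big\ra_r+\frac{\la k\ra_r^2}{\omega(r)}\ .
\label{localBM}
\end{equation}
This is an infinitesimal form of the classical Brunn-Minkowski inequality (compare \cite{Co}). To verify it, let $W_s=W+sk+\frac{s^2}2(|\nabla k|_W^2+\varepsilon)$, with $\varepsilon>0$. Its Hessian in $(s,z)$ is positive definite at $s=0$. So it is jointly convex for $z\in\{W<r+1\}$ and small $|s|$, and the volume of $\{W<r+1\}\cap\{W_s<r\}$ is log-concave in $s$ near $0$. The first two derivatives of this volume at $s=0$ are $-\la k\ra_r$ and $\frac d{dr}\la k^2\ra_r-\la|\nabla k|_W^2+\varepsilon\ra_r$. Letting $\varepsilon\to0$ gives (\ref{localBM}).

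For $r_0<r\leq R$, define
$$\chi=e^{r-R}\ ,\qquad\bar f=\frac{\la f\ra_r}{\omega'}\ ,\qquad\beta=\Phi\,\frac{G(r)}{G(R)}\ ,\qquad g=\chi\beta\ ,\qquad\sigma=\frac\beta{\omega'}-\bar f\ .$$
Then $\la f+\sigma(r)\ra_r=\beta$, and
$$I(r):=\big\la(f+\sigma(r))^2\big\ra_r=\big\la(f-\bar f)^2\big\ra_r+\frac{\beta^2}{\omega'}\ .$$
Let $H=\chi I-2\sigma g$. With $\sigma=\sigma(R)$, the quantity to be estimated is $H(R)$.

We check that $H(r)\to0$ as $r\to r_0$. The function $\omega$ is log-concave, so $\omega/\omega'$ is bounded on $(r_0,R]$. Also $\beta=O(\omega)$. Thus $\sigma$ is bounded, while $g$ and $\beta^2/\omega'$ tend to $0$. If $z_0$ is the minimum point of $W$, then $|\nabla W(z)|\geq c|z-z_0|$. Hence $\la(f-\bar f)^2\ra_r\leq\la(f-f(z_0))^2\ra_r\to0$.

By (\ref{localBM}), $I'\leq\la|\nabla f|_W^2\ra_r+\beta^2/\omega+2\sigma'\beta$. The terms containing $\sigma'$ cancel in $H'$, and we obtain
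$$H'\leq\chi\big\la|\nabla f|_W^2\big\ra_r+\chi I+\frac{\chi\beta^2}\omega-2\sigma g'\ .$$
Since $\chi\leq1$, we have $\chi I\leq\la(f-\bar f)^2\ra_r+\chi\beta^2/\omega'$. Moreover,
$$-2\sigma g'=2\bar fg'-\frac{2\beta g'}{\omega'}\leq\omega'\bar f^{\,2}+\frac{g'^2-2\beta g'}{\omega'}\ .$$
Substituting $\beta=g/\chi$, we arrive at
\begin{equation}
H'\leq\la f^2\ra_r+\chi\big\la|\nabla f|_W^2\big\ra_r+\frac{(g'-g)^2}{\chi\omega'}+\bigg[\frac{g^2}{\chi\omega}-\Big(\frac1\chi-1\Big)\frac{g'^2}{\omega'}\bigg]\ .
\label{H-prime}
\end{equation}
Integrate over $(r_0,R)$. The first two terms give the two integrals over $\Omega$ in the statement. Since $g'-g=e^{-R}\Phi\,\omega'/G(R)$, the third gives $e^{-R}\Phi^2/G(R)$. The same formula shows that $g'=O(\omega')$, so $g'^2/\omega'$ is integrable. By the Cauchy-Schwarz inequality, $g(r)^2\leq\omega(r)\int_{r_0}^rg'^2/\omega'$. Therefore
$$\int_{r_0}^R\frac{g^2}{\chi\omega}\,dr\leq\int_{r_0}^R\frac{g'(s)^2}{\omega'(s)}\int_s^Re^{R-r}dr\,ds=\int_{r_0}^R\Big(\frac1\chi-1\Big)\frac{g'^2}{\omega'}\,ds\ .$$
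So the bracket in (\ref{H-prime}) has non-positive integral. $\Box$
\\
\\
Proof of Theorem \ref{main}:\\
By adding a zero summand, we may assume that $m\geq2$. If $Z_0$ has no density, then every $Z_t$ is supported in a hyperplane and $Q_v(Z_t)\equiv1$. Otherwise, Theorem \ref{CuSa} shows that $Q_v(Z_t)$ is continuous in $t$, and also under weak approximation of the $X_i$ by log-concave vectors. Hence we may assume that the $X_i$ have regular potentials.

A continuous function on $\R$ is concave if, at each point, it is touched from above by a $C^2$ function with non-positive second derivative at that point. Dilations preserve regularity, so we only need to do this at the origin, in an arbitrary direction $(a_1,\dots,a_m)$. We use the notation introduced before Lemma \ref{conditional}.

Choose $R$ so that $\Omega=\{W<R\}$ has volume $v$, and put $c=e^{-R}$. Let $f=\dv u$ and $\Phi=\int_\Omega f$, and take $\sigma$ from Lemma \ref{levels}. Define
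$$q(t)=\int_{\R^n}\big(p_t-ce^{\sigma t}\big)_++ce^{\sigma t}v\ .$$
The integral of $p_t$ over any set of volume at most $v$ is at most $q(t)$, and $q(0)=\int_\Omega p$. Thus $q$ touches the concentration function from above at $t=0$. It remains to prove that
\begin{equation}
q''(0)\leq q'(0)^2/q(0)\ .
\label{goal}
\end{equation}

For small $t$, the convex set $\{p_t>ce^{\sigma t}\}$ is a smooth perturbation of $\Omega$. So $q$ is smooth near $0$, and
$$q'(0)=\int_\Omega\dot p\ ,\qquad q''(0)=\int_\Omega\ddot p+\int_{\partial\Omega}\frac{(\dot p-c\sigma)^2}{|\nabla p|}\ .$$
On $\partial\Omega$ we have $p=c$ and $\nu=\nabla W/|\nabla W|$. By (\ref{evolution}) and the divergence theorem, $q'(0)=-c\,\Phi$ and
\begin{eqnarray*}
\frac1c\int_\Omega\ddot p&=&\int_{\partial\Omega}\Big((Du)u+fu-(u\cdot\nabla W)u-w+\dv C-C\nabla W\Big)\cdot\nu\ ,\\
\frac1c\int_{\partial\Omega}\frac{(\dot p-c\sigma)^2}{|\nabla p|}&=&\int_{\partial\Omega}\Big((u\cdot\nabla W)u-2(f+\sigma)u\Big)\cdot\nu+\int_{\partial\Omega}\frac{(f+\sigma)^2}{|\nabla W|}\ .
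\end{eqnarray*}
Add these and use $\dv\big((Du)u-fu-w\big)=-\Theta-f^2$. The result is
\begin{equation}
\frac{q''(0)}c=-\int_\Omega(\Theta+f^2)+\int_{\partial\Omega}(\dv C-C\nabla W)\cdot\nu+\int_{\partial\Omega}\frac{(f+\sigma)^2}{|\nabla W|}-2\sigma\Phi\ .
\label{second-q}
\end{equation}
In the second integral we may insert the factor $e^{W-R}$, which equals $1$ on $\partial\Omega$. The divergence theorem, the inequality $C\geq0$ and Lemma \ref{conditional} (ii) then give
\begin{eqnarray*}
\int_{\partial\Omega}(\dv C-C\nabla W)\cdot\nu&=&\int_\Omega e^{W-R}\big(\dv\dv C-C:D^2W-\nabla W\cdot C\nabla W\big)\\
&\leq&\int_\Omega e^{W-R}\big(\Theta-|\nabla f|_W^2\big)\ .
\end{eqnarray*}
Inserting this and Lemma \ref{levels} in (\ref{second-q}), we find
$$q''(0)\leq\frac{c^2\Phi^2}{q(0)}-c\int_\Omega\big(1-e^{W-R}\big)\,\Theta\ .$$
By Lemma \ref{conditional} (i), the last integral is non-negative. This proves (\ref{goal}). $\Box$

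\section{The trace inequality for convex bodies}

In this section we pass to uniform measures in Theorem \ref{trace}.

\begin{theorem}\label{bodies}
Let $K$ be a convex body in $\R^n$ with centroid at the origin.
\begin{enumerate}[i)]
\item If $K$ is isotropic, then for every symmetric matrix $S$,
\begin{equation}
\int_{\partial K}\frac{(Sx\cdot\nu)^2}{x\cdot\nu}\leq|K|\tr(S^2)\ .
\label{body-S}
\end{equation}
Equality holds for all such $S$ if and only if $K$ is a simplex.
\item For $a\in L^2(\partial K)$, the matrix $B=\int_{\partial K}a\ x\otimes\nu$ satisfies $\tr(B^2)\leq|K|\int_{\partial K}a^2\ x\cdot\nu$.
\end{enumerate}
\end{theorem}
Proof. Fix a symmetric matrix $S_0$. For a convex body $L$ with centroid $x_L$ and covariance matrix $\Sigma_L$, put $S_L=S_0\Sigma_L^{-1}$. We claim that, for every continuous function $a=a(x,\nu)$ on $\R^n\times S^{n-1}$,
\begin{equation}
\int_{\partial L}\Big(2a\,S_L(x-x_L)\cdot\nu-a^2\,(x-x_L)\cdot\nu\Big)\leq|L|\tr(S_L^2)\ .
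\label{body-a}
\end{equation}

First let $L=\{x\ |\ b_i\cdot x\leq1,\ i=1,\dots,m\}$ be a polytope with distinct facets $F_1,\dots,F_m$, and suppose instead that $a$ is a constant $a_i$ on $F_i$. Take a smooth convex function $k$ on $\R$ that is zero on $(-\infty,0]$, positive on $(0,\infty)$ and affine on $[1,\infty)$. Put $V_0=\varepsilon|x|^2$, $a_0=0$ and $V_i=k((b_i\cdot x-1)/\varepsilon)$. The potential $V_0+\dots+V_m$ is regular. As $\varepsilon\to0$, the corresponding measure tends to the uniform measure on $L$, together with its moments. Substitute $b_i\cdot x=1+\varepsilon r$ and use $\int k'e^{-k}\,dr=1$. Dominated convergence gives
$$\E\big[(x-\E x)\otimes\nabla V_i\big]\longrightarrow\frac1{|L|}\int_{F_i}(x-x_L)\otimes\nu\ ,\qquad i=1,\dots,m\ .$$
So (\ref{body-a}) is the limit of (\ref{trace-S}), applied to the centered translates of these measures.

For a fixed continuous $a$, both sides of (\ref{body-a}) are continuous in $L$, by the weak continuity of support measures \cite[Theorem 4.2.1]{Sch}. Every convex body is a limit of strictly convex bodies, and hence of polytopes whose largest facet diameter tends to $0$. On these polytopes, $a$ is uniformly close to a function that is constant on each facet. This proves the claim.

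Both (i) and (ii) are invariant under dilations, and (ii) is invariant under $GL_n$. So assume that $\Sigma_K=I$. Take $L=K$ and $S_0=S$, and let $a$ be equal to $(Sx\cdot\nu)/(x\cdot\nu)$ on $\partial K$. This is possible because $x\cdot\nu=h_K(\nu)$ is bounded away from $0$ there. We get (\ref{body-S}).

For (ii), let $S=(B+B^T)/2$. By the Cauchy-Schwarz inequality and (\ref{body-S}),
$$\big(\tr(S^2)\big)^2=\Big(\int_{\partial K}a\ Sx\cdot\nu\Big)^2\leq|K|\tr(S^2)\int_{\partial K}a^2\ x\cdot\nu\ .$$
Since $\tr(B^2)\leq\tr(S^2)$, part (ii) follows.

It remains to treat equality. The difference of the two sides of (\ref{body-S}) is a non-negative quadratic form in $S$. It vanishes exactly when its trace does. Summing over an orthonormal basis of the symmetric matrices, and using $\int_{\partial K}x\cdot\nu=n|K|$ and $\int_{\partial K}|x|^2\,x\cdot\nu=n(n+2)|K|$, we find that this trace is
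$$\frac{n(n+1)}2|K|-\frac12\int_{\partial K}\frac{|x|^2+(x\cdot\nu)^2}{x\cdot\nu}=\frac12\int_{\partial K}\Big(\frac n{n+2}-\frac1{h_K(\nu)^2}\Big)|x|^2\ x\cdot\nu\ .$$
For a unit vector $\xi$, Theorem \ref{Ber} with $f(x)=h_K(\xi)-x\cdot\xi$ gives $h_K(\xi)^2\geq(n+2)/n$, which is the inradius bound of \cite{KLS}. Equality means that $K$ is a cone whose base has outer normal $\xi$. So the trace vanishes if and only if this happens for $\xi=\nu(x)$, for almost every $x\in\partial K$.

A simplex has this property. Conversely, the convex hull of the centroid and any such base has volume $|K|/(n+1)$, and these hulls do not overlap. If the bases cover almost all of $\partial K$, there are exactly $n+1$ of them, and $K$ is a simplex. $\Box$

\begin{remark}\label{remark-lbm}
Theorem \ref{A} follows from the case of (\ref{body-S}) in which $S$ has rank one. Let $\xi_1,\dots,\xi_m$ be pairwise non-parallel unit vectors spanning $\R^n$. For $h\in(0,\infty)^m$, let $P(h)=\{x\ |\ |x\cdot\xi_i|\leq h_i,\ \forall i\}$ and $F(h)=|P(h)|$. The function $F$ is $C^1$ and piecewise polynomial. Fix $h$ inside one of the pieces, put $h_i(y)=h_i(1+a_iy)$, and consider
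$$K=\big\{(x,y)\in\R^n\times I\ \big|\ x\in P(h(y))\big\}\ ,$$
where $I$ is a short interval with $\int_IyF(h(y))\,dy=0$. A linear change of $x$ alone makes $K$ isotropic. So (\ref{body-S}) holds for $S(x,y)=(0,y)$. Subtract from it the identity $\int_{\partial K}S(x,y)\cdot\nu=|K|$. The top and bottom facets cancel, and what remains is
$$\int_Iy\,F(h(y))\sum_{i=1}^ma_i\,\frac{\partial\log F}{\partial\log h_i}(h(y))\ dy\leq0\ .$$
Shrinking $I$ to $0$ shows that the sum has non-positive derivative at $y=0$. Hence $\log F$ is concave in $(\log h_1,\dots,\log h_m)$. As in \cite{Sa1}, Theorem \ref{A} follows by letting the $\xi_i$ fill the sphere.
\end{remark}

\section{Entropies and the dual log-Brunn-Minkowski inequality}

We close with the limiting cases of Theorem \ref{main}. Assume that $Z_0$ has a density. As $v\to0$, the ratio $Q_v(Z_t)/v$ tends to the supremum of the density of $Z_t$, which is therefore log-concave in $t$. For symmetric $X_i$, the supremum is attained at the origin. If $X_1$ has law $\mu$ and $X_2$ is uniform on $K$, the density of $X_1+e^sX_2$ at $0$ is $\mu(e^sK)/|e^sK|$, and we get the B-theorem. If the $X_i$ are uniform on symmetric segments, we get the log-concavity of the volume of central sections of $\prod[-e^{t_i},e^{t_i}]$. This is the statement on $F$ in Remark \ref{remark-lbm}, and so gives Theorem \ref{A}.

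The next corollary contains Theorem \ref{C}, and strengthens it for orders below one.

\begin{corollary}\label{renyi}
The function $(t,\rho)\mapsto h_{\rho/(1+\rho)}(Z_t)$ is jointly convex on $\R^m\times(0,\infty)$. For $1\leq\alpha\leq\infty$, the function $t\mapsto h_\alpha(Z_t)$ is convex.
\end{corollary}
Proof. The orders $1$ and $\infty$ follow by continuity, so let $\alpha\neq1$ be finite and $\rho=\alpha/(1-\alpha)$. For $Z$ with log-concave density $p$, define
$$\Gamma(Z)=\sup_{0<\theta<1}\big[\log\mathcal V_\theta(Z)+\rho\log(1-\theta)\big]\ \textnormal{ if }\alpha<1\ ,\qquad\Gamma(Z)=\inf_{s\in\R}\big[s+\rho\log Q_{e^s}(Z)\big]\ \textnormal{ if }\alpha>1\ .$$
By Corollary \ref{quantile}, $\Gamma(Z_t)$ is convex in $(t,\rho)$ in the first case. In the second case $\rho<0$, and $\Gamma(Z_t)$ is convex in $t$, as a partial infimum of a jointly convex function. Let $Z^{(k)}\in\R^{nk}$ consist of $k$ independent copies of $Z$. Since $Z_t^{(k)}=\sum e^{t_i}X_i^{(k)}$, it suffices to show that $\Gamma(Z^{(k)})/k\to h_\alpha(Z)$.

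Put $\Lambda=\log\int p^\alpha$, so that $h_\alpha(Z)=(1+\rho)\Lambda$. For $\alpha>1$, H\"older's inequality gives $\Gamma\geq h_\alpha$. For $\alpha<1$, the set $\{p>c\}$ has volume at most $c^{-\alpha}e^\Lambda$, and its complement has probability at most $c^{1-\alpha}e^\Lambda$. Choosing $c$ to make the last number $1-\theta$ gives $\Gamma\leq h_\alpha$. These bounds also apply to $Z^{(k)}$, whose entropy is $kh_\alpha(Z)$.

For the opposite bounds, let $\ell=e^{-\Lambda}\int p^\alpha\log p$, and let $\Omega_k$ be the set where the logarithm of the density of $Z^{(k)}$ is within $\varepsilon k$ of $k\ell$. The law of large numbers for the density $e^{-\Lambda}p^\alpha$ gives, for large $k$,
$$\log|\Omega_k|=k\big(\Lambda-\alpha\ell+O(\varepsilon)\big)\ ,\qquad\log\PP(Z^{(k)}\in\Omega_k)=k\big(\Lambda+(1-\alpha)\ell+O(\varepsilon)\big)\ .$$
If $\alpha>1$, take $e^s=|\Omega_k|$. If $\alpha<1$, take $1-\theta=\frac14|\Omega_k|e^{k(\ell-\varepsilon)}$; a set of probability at least $\theta$ must then cover half of $\Omega_k$, so $\mathcal V_\theta\geq|\Omega_k|/2$. In either case, $\Gamma(Z^{(k)})=k\big(h_\alpha(Z)+O(\varepsilon)\big)$. $\Box$
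\\
\\
Letting the order tend to zero, we obtain Theorem \ref{B}. It is the case $p=\infty$, $K_i=[0,x_i]$ of the following statement on Firey sums.

\begin{corollary}\label{firey}
Let $K_1,\dots,K_m\subseteq\R^n$ be compact convex sets containing the origin, and let $1\leq p\leq\infty$. Let $L_t$ have support function $\big(\sum e^{pt_i}h_{K_i}^p\big)^{1/p}$. Then $t\mapsto|L_t|$ is log-convex.
\end{corollary}
Proof. By continuity, assume that $1<p<\infty$ and that the origin is interior to every $K_i$. Let $q=p/(p-1)$, let $X_i$ have potential $\|x\|_{K_i}^q$, and let $f_t$ be the density of $Z_t$. By Laplace's method,
$$\lim_{\alpha\to0}\ -\alpha\log f_t\big(\alpha^{-1/q}z\big)=\min\Big\{\sum\|x_i\|_{K_i}^q\ \Big|\ \sum e^{t_i}x_i=z\Big\}=\|z\|_{L_t}^q\ .$$
The functions on the left are convex, so for small $\alpha$ they have a common lower bound $c|z|-C$, with $c>0$. By dominated convergence, $\alpha^{n/q}\int f_t^\alpha$ tends to $\int e^{-\|z\|_{L_t}^q}dz=c_{n,q}|L_t|$. For $\alpha<1$, the function $t\mapsto\int f_t^\alpha$ is log-convex by Corollary \ref{renyi}, and so is the limit. $\Box$

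\end{document}
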